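\documentclass[a4paper,twoside]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{lab}[prop]{}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{rems}[prop]{Remarks}

\renewcommand{\subset}{\subseteq}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\x}{{\mathtt{x}}}
\newcommand{\e}{{\mathrm{e}}}
\newcommand{\sfS}{\mathsf{S}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Sum of squares length of rational forms}
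\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a form of degree $2d$ in $n$ variables with rational
coefficients that is a sum of $r$ squares of real forms, where
$r>2^{n+2}$. We prove that $f$ is a sum of $r$ squares of rational
forms, provided that $f$ avoids a certain hypersurface. The threshold
is independent of $d$, and above it the real and the rational length
of a general form are equal. This follows from a Hasse principle,
with weak approximation, for representations of a form by $k$-th
powers of forms, in which the number of terms needed depends only on
$n$ and~$k$. We also show that every sum of squares of rational forms
of degree $d$ is a sum of $O(d^{(n-1)/2})$ such squares. Up to a
constant factor, this extends the bound of Choi, Lam and Reznick from
$\R$ to~$\Q$.
\end{abstract}

\maketitle


\section*{Introduction}

The length $\ell(f)$ of a sum of squares $f\in\R[x_1,\dots,x_n]$ is
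the least number of squares of real polynomials that add up to $f$.
For forms of degree $2d$, Choi, Lam and Reznick \cite{clr} showed
$\ell(f)=O(d^{(n-1)/2})$. Scheiderer \cite{sch} gave strong lower
bounds for the maximal length $p(n,2d)$. He also showed that every
integer from the generic complex length, which is at most $2^{n-1}$,
up to $p(n,2d)$ is the length of all forms in some non-empty open
set.

If a sum of squares is to serve as an exact certificate of
positivity, one wants rational coefficients. Much less is known about
the corresponding length $\ell_\Q(f)$. For binary forms, Pourchet
\cite{po} proved that five squares suffice in every degree. His
theorem rests on the arithmetic of a polynomial ring in one variable,
and these tools are missing for $n\ge3$. In fact a rational form can
then be a sum of squares over $\R$ without being one over $\Q$
\cite{schq}. Such forms lie on the boundary of the sums of squares
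cone. But even in the interior we know of no earlier bound for
$\ell_\Q(f)$ in terms of $\ell(f)$ and~$n$.

Our first main result says that, in general, rationality costs no
additional squares. For all $n$ and $d$, and every rational form $f$
of degree $2d$ that is a real sum of squares and lies outside a
certain hypersurface, we prove
$$\ell(f)\>\le\>\ell_\Q(f)\>\le\>\max\bigl\{\ell(f),\>2^{n+2}+1
\bigr\}$$
(Theorem \ref{length}). More precisely, let $f=p_1^2+\cdots+p_r^2$ be
a real representation with $r>2^{n+2}$, such that the ideal generated
by the $p_i$ contains all forms of degree $2d$. Then this
representation is a limit of rational representations of the same
form $f$. The analogous statement holds for $k$-th powers. Both are
cases of a Hasse principle for the equation $\sum_ic_ip_i^k=f$ that
is uniform in the degree (Theorem~\ref{hasse}).

Comparing coefficients turns this equation into a system of
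diophantine equations, and we treat it by the circle method. The
number of equations grows with $d$, while some of their linear
combinations involve only $r$ linear forms in the unknowns. The
general theorems of Birch \cite{bi} and Rydin Myerson \cite{rm} are
therefore of no use here. Their place is taken by a mean value
estimate (Theorem \ref{mean}) whose exponent is independent of $d$.
To prove it we reveal the coefficients of a frequency one at a time,
in lexicographic order, and show that a large exponential sum leaves
few choices at most steps. The model for this is the way in which a
Hankel matrix of small rank is recovered in the decoding algorithms
of Berlekamp--Massey \cite{ma} and Feng--Rao~\cite{fr}.

Our second main result needs no genericity assumption. Every sum of
squares of rational forms of degree $d$ is a sum of at most
$7\sqrt N+5$ such squares, where $N$ is the number of monomials of
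degree $2d$ (Corollary \ref{pythq}). This is $O(d^{(n-1)/2})$, as
over $\R$, whereas the best earlier bound known to us has order
$d^{n-2}$. We deduce it from a rational version of the
Barvinok--Pataki rank bound, valid for arbitrary semidefinite
programs.

Section \ref{secreview} collects notation and earlier results. In
Section \ref{seclength} we state the Hasse principle and derive its
consequences for lengths. The mean value estimate is proved in
Section \ref{secmean}, and the Hasse principle in Section
\ref{seccircle}. Section \ref{secpyth}, which can be read
independently, contains the bound for the rational Pythagoras number.

We point out that these results compare rational lengths with real
ones. They do not determine the real numbers $p(n,2d)$ for $n\ge4$.


\section{Review of known bounds}\label{secreview}

\begin{lab}
Let $\x=(x_1,\dots,x_n)$. For a ring $K$ we write $K[\x]_h$ for the
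module of forms of degree $h$. Its rank is
$$N_h\>:=\>\binom{n+h-1}{n-1}.$$
Let $\Sigma_{n,2d}\subset\R[\x]_{2d}$ be the cone of sums of squares.
For $f\in\Sigma_{n,2d}$ let $\ell(f)$ be the least $r$ such that
$f=p_1^2+\cdots+p_r^2$ with $p_i\in\R[\x]_d$, and put
$\Sigma_{n,2d}(r)=\{f\in\Sigma_{n,2d}\colon\ell(f)\le r\}$. For
rational $f$ we define $\ell_\Q(f)$ in the same way with
$p_i\in\Q[\x]_d$, and set $\ell_\Q(f)=\infty$ if no such
representation exists. The \emph{Pythagoras numbers} $p(n,2d)$ and
$p_\Q(n,2d)$ are the largest finite values of $\ell$ and $\ell_\Q$ on
forms of degree~$2d$.
\end{lab}

\begin{lab}\label{real}%
The number $p=p(n,2d)$ satisfies $\binom{p+1}2\le N_{2d}$ \cite{clr}.
This is also a case of the rank bound of Barvinok \cite{ba} and
Pataki \cite{pa}. Scheiderer \cite{sch} proved $p(3,2d)\ge d+1$. He
also showed that $p(n,2d)$ has exact order $d^{(n-1)/2}$ for $n\ge4$,
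if a conjecture of Iarrobino and Kanev holds. The equality
$p(3,2d)=d+1$ was obtained for $4\le d\le6$ by Blekherman, Dunbar and
Sinn \cite{bds}, and recently for all $d\ge2$ in \cite{zh}.

Fr\"oberg, Ottaviani and Shapiro \cite{fos} proved that a general
complex form of degree $kd$ in $n$ variables is a sum of $k^{n-1}$
$k$-th powers of forms of degree $d$. Together with \cite{sch},
Section~2, this shows that every $r$ with $2^{n-1}\le r\le p(n,2d)$
is a \emph{typical length}, that is, $\ell=r$ holds on a non-empty
open subset of $\R[\x]_{2d}$. The number $p(n,2d)$ itself is always
typical.
\end{lab}

\begin{lab}\label{rational}%
A rational form in the interior of $\Sigma_{n,2d}$ has a positive
definite rational Gram matrix, so it is a sum of squares over $\Q$
(see \cite{hi}). Hence $p(n,2d)\le p_\Q(n,2d)$. On the boundary of
$\Sigma_{3,4}$ there are rational forms with $\ell_\Q(f)=\infty$
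\cite{schq}.

By the Hasse--Minkowski theorem, a positive semidefinite rational
quadratic form of rank $\rho$ is a sum of $\rho+3$ squares of
rational linear forms, a fact that goes back to Mordell. This gives
$p_\Q(n,2d)\le N_d+3$. Pourchet \cite{po} proved $p_\Q(2,2d)\le5$.
Combining his result with Leep's theorem on sums of squares of linear
forms over $\Q[t]$ (see \cite{le} and \cite{sch}, Section~1) one gets
$$p_\Q(n,2d)\>\le\>5\binom{n+d-2}{n-2}.$$
\end{lab}

\begin{lab}
The identity $p_1^2+\cdots+p_r^2=f$ is a system of $N_{2d}$ quadratic
equations in $rN_d$ unknowns. Evaluation at a rational point of
$\R^n$ gives a member of rank $r$ in the associated pencil of
quadratic forms. For a system of $R$ quadrics, Birch's theorem
\cite{bi} needs all ranks to be at least of order $R^2$, and Rydin
Myerson's theorem \cite{rm} needs them to exceed $8R$. Here this
would mean $r>8N_{2d}$, which is far beyond the bounds in
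\ref{rational}. For $d=1$ the circle method has been applied to
identities between forms, see Brandes \cite{br}. Over finite fields,
Browning and Vishe \cite{bv} count polynomial solutions in one
variable under hypotheses that do not depend on their degree.
\end{lab}


\section{Rational length and real length}\label{seclength}

\begin{lab}\label{setup}%
Fix $n,\,d\ge1$, $k\ge2$ and nonzero integers $c_1,\dots,c_r$. For a
field $K$ of characteristic zero consider
$$\phi\colon(K[\x]_d)^r\to K[\x]_{kd},\qquad
\phi(p_1,\dots,p_r)\>=\>c_1p_1^k+\cdots+c_rp_r^k.$$
We call a tuple $p=(p_1,\dots,p_r)$ \emph{regular} if the
differential of $\phi$ at $p$ is surjective, that is, if
$$p_1^{k-1}K[\x]_d+\cdots+p_r^{k-1}K[\x]_d\>=\>K[\x]_{kd}.$$
This is a Zariski open condition, and it is preserved when further
entries are added to the tuple. By the theorem from \cite{fos} quoted
in \ref{real}, and by generic smoothness, there is a regular tuple
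with $k^{n-1}$ entries. It can be chosen over $\Q$. Put
$$r(n,k)\>:=\>2^{k-1}\prod_{j=2}^k\,(j^n+2^n),\qquad\text{so that}
\quad r(n,2)=2^{n+2}.$$
The letter $\nu$ denotes a place of $\Q$, either a prime or $\infty$.
\end{lab}

\begin{thm}\label{hasse}%
Let $r>r(n,k)$, let $d\ge1$ be arbitrary, and let $f\in\Q[\x]_{kd}$.
Assume that for every place $\nu$ the equation $\phi(p)=f$ has a
regular solution $p^{(\nu)}$ over $\Q_\nu$. Then it has a solution
over $\Q$. This solution can be chosen arbitrarily close to
$p^{(\nu)}$ for all $\nu$ in any given finite set of places.
\end{thm}

The proof occupies Sections \ref{secmean} and \ref{seccircle}. For
sums of powers, only the real place matters:

\begin{thm}\label{powers}%
Let $r>r(n,k)$ and $f\in\Q[\x]_{kd}$. Every regular real solution of
$p_1^k+\cdots+p_r^k=f$ is a limit of rational solutions.
\end{thm}

\begin{proof}
By Theorem \ref{hasse} it suffices to find a regular solution over
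$\Q_\nu$ for every prime $\nu$. Let $(a_1,\dots,a_t)$ be a regular
tuple of integral forms, with $t=k^{n-1}$. By the local theory of
Waring's problem there are $z_1,\dots,z_{4k}\in\Z_\nu$, not all zero,
with $\sum_jz_j^k=0$ (\cite{va}, Section 2.6). Note that
$4kt=4k^n\le r(n,k)$. The forms $z_ja_i$, padded with zeros,
therefore make up a regular $r$-tuple over $\Z_\nu$ that represents
$0$. By the implicit function theorem, every form near $0$ has a
regular representation over $\Q_\nu$. By homogeneity the same holds
for every form.
\end{proof}

\begin{lab}
Now let $k=2$ and $c_i=1$. We call $f\in\Sigma_{n,2d}$ \emph{regular}
if every representation of $f$ as a sum of real squares is regular.
After an orthogonal transformation, which does not change the span of
the $p_i$, any representation has at most $N_d$ nonzero terms. So the
forms that are not regular are critical values of $\phi$ for $r=N_d$.
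By Sard's theorem they lie on an algebraic hypersurface in
$\R[\x]_{2d}$.
\end{lab}

\begin{thm}\label{length}%
Let $n,\,d\ge1$. Every regular form $f\in\Sigma_{n,2d}$ with rational
coefficients satisfies
$$\ell(f)\>\le\>\ell_\Q(f)\>\le\>\max\bigl\{\ell(f),\>2^{n+2}+1
\bigr\}.$$
In particular, $\ell_\Q(f)=\ell(f)$ if $\ell(f)>2^{n+2}$.
\end{thm}

\begin{proof}
Take a shortest real representation, pad it with zeros if it has at
most $2^{n+2}$ terms, and apply Theorem \ref{powers}.
\end{proof}

\begin{cor}
Let $n\ge3$ and $d\ge2^{n+2}$. The maximum of $\ell_\Q$ on the
regular rational forms in $\Sigma_{n,2d}$ is exactly $p(n,2d)$. For
every $r$ with $2^{n+2}<r\le p(n,2d)$ there is a non-empty open set
in which all rational forms have $\ell_\Q(f)=r$.
\end{cor}

\begin{proof}
We have $p(n,2d)\ge p(3,2d)\ge d+1>2^{n+2}$. Each such $r$ is a
typical length by \ref{real}, so the claims follow from Theorem
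\ref{length}.
\end{proof}

In the interior of the cone, regularity can be dropped at the price
of a bounded number of squares:

\begin{cor}\label{interior}%
If $f\in\Q[\x]_{2d}$ lies in the interior of $\Sigma_{n,2d}(r)$, then
$$\ell_\Q(f)\>\le\>\max\bigl\{r+2^{n-1},\>2^{n+2}+1\bigr\}.$$
With $r=p(n,2d)$ this applies to every rational form in the interior
of $\Sigma_{n,2d}$.
\end{cor}

\begin{proof}
Let $(a_i)$ be a regular tuple with $2^{n-1}$ entries. For small
$\epsilon>0$ the form $f-\sum_i(\epsilon a_i)^2$ is a sum of $r$ real
squares. So $f$ has a regular real representation with $r+2^{n-1}$
terms, and we conclude as before.
\end{proof}

\begin{rems}
\hfil
\smallskip

1.\
The regularity hypothesis cannot be omitted from Theorems
\ref{powers} and \ref{length}, because of the forms with
$\ell_\Q(f)=\infty$ from \cite{schq}. Some threshold is needed as
well: the regular form $x_1^2+7x_2^2$ has $\ell=2$ and $\ell_\Q=5$.
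\smallskip

2.\
A regular tuple of squares satisfies $rN_d\ge N_{2d}$, which forces
$r\ge2^{n-1}$ when $d$ is large. So the threshold $2^{n+2}$ is eight
times the smallest length that a regular form of large degree can
have. We do not know the optimal threshold.
\end{rems}


\section{A mean value estimate}\label{secmean}

\begin{lab}\label{sums}%
Write $\e(\theta)=\exp(2\pi i\theta)$, and let $\|\theta\|$ be the
distance from $\theta$ to the nearest integer. For a form $u$ let
$|u|$ be the largest absolute value of a coefficient. The torus
$\T_h=\Hom(\Z[\x]_h,\R/\Z)$ has coordinates
$\alpha_\gamma=\alpha(\x^\gamma)$ and carries the Haar probability
measure.

In this section and the next, $P$ is a large integer and $\epsilon>0$
is arbitrary. Implied constants may depend on $\epsilon$ and on all
fixed data, including $d$, but not on $P$. Only the exponents that we
obtain have to be independent of~$d$.

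By a \emph{box} in $\R[\x]_d$ we mean a product of compact intervals
with lengths in $(0,1]$. Fix a box $\mathcal K$, integers $c\ne0$ and
$m\ge1$, and $p^0\in\Z[\x]_d$. For $\alpha\in\T_{kd}$ put
$$S(\alpha)\>=\>\sum_p\e\bigl(c\,\alpha(p^k)\bigr),$$
summed over all $p\in\Z[\x]_d\cap P\mathcal K$ with
$p\equiv p^0\pmod m$.
\end{lab}

\begin{thm}\label{mean}%
With $r_0=r(n,k)$ we have
$$\int_{\T_{kd}}|S(\alpha)|^{r_0}\,d\alpha\>\ll\>
P^{\,r_0N_d-kN_{kd}+\epsilon}.$$
\end{thm}

The main step is the bilinear estimate in Proposition
\ref{bilinear}. We begin with some preparations.

\begin{lab}\label{fejer}%
For an integer $Q\ge1$, a \emph{random form of degree $h$ and size
$Q$} is a difference $u=u'-u''$, where the coefficients of
$u',u''\in\Z[\x]_h$ are independent and uniformly distributed on
$\{1,\dots,Q\}$. We have $|u|<Q$. Each value $u_0$ is taken with
probability at most $Q^{-N_h}$, and with probability at least
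$(2Q)^{-N_h}$ if $|u_0|\le Q/2$. For $\lambda\in\T_h$,
$$\E\,\e(\lambda(u))\>=\>\prod_\gamma F_Q(\lambda_\gamma),\qquad
F_Q(\theta):=\Bigl|\frac1Q\sum_{t=1}^Q\e(t\theta)\Bigr|^2.$$
The function $F_Q$ satisfies
$0\le F_Q(\theta)\le\min\{1,(Q\|\theta\|)^{-1}\}$, and
$F_Q(\theta)\ge\frac14$ for $\|\theta\|\le\frac1{6Q}$. Different
random forms are always taken to be independent.
\end{lab}

\begin{lem}\label{pigeon}%
Let $L_1,\dots,L_w\colon\Z[\x]_h\to\R/\Z$ be homomorphisms, let
$Q\ge1$ and $0<\eta\le1$. Every finite set $Y\subset\Z[\x]_h$ has a
subset $\Omega$ such that $\|L_i(u-u')\|\le\eta/Q$ for all
$u,u'\in\Omega$ and all $i$, and
$$\sum_{u\in Y}\prod_{i=1}^w\min\Bigl\{1,\frac1{Q\|L_i(u)\|}\Bigr\}
\>\ll\>(\log2Q)^w\,|\Omega|.$$
The implied constant depends only on $w$ and $\eta$.
\end{lem}

\begin{proof}
Cut $\R/\Z$ into $\lceil Q/\eta\rceil$ equal arcs. The suprema of
$\min\{1,(Q\|\theta\|)^{-1}\}$ over these arcs add up to
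$O(\log2Q)$. Sort the elements $u\in Y$ according to the arcs that
contain $L_1(u),\dots,L_w(u)$, and let $\Omega$ be a largest class.
\end{proof}

\begin{lem}\label{split}%
Let $j\ge1$. For each monomial $\x^\gamma$ of degree $(j+1)d$ one can
choose a factorization $\x^\gamma=\x^{a(\gamma)}\x^{b(\gamma)}$ into
monomials of degrees $d$ and $jd$, in such a way that the fibres of
$\gamma\mapsto a(\gamma)$ have at most $(j+1)^{n-1}$ elements and
those of $\gamma\mapsto b(\gamma)$ have at most $2^{n-1}$.
\end{lem}

\begin{proof}
Let $g_i=\gamma_1+\cdots+\gamma_i$. The functions
$g\mapsto\lfloor g/(j+1)\rfloor$ and
$g\mapsto g-\lfloor g/(j+1)\rfloor$ are nondecreasing on $\Z$, with
fibres of size at most $j+1$ and $2$ respectively. Apply them to
$g_1,\dots,g_n$ to get the partial sums of $a(\gamma)$ and
$b(\gamma)$. The bounds follow since $g_n$ is fixed.
\end{proof}

\begin{lem}\label{onecoord}%
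Fix $j\ge1$, and let $Q$ be an integer with $P\ll Q\ll P^j$. Let $T$
be a non-empty set of integers in $[-2Q,2Q]$, and let
$1\le\tau\le5P$. Let $\Theta$ be the set of all $\theta\in\R/\Z$ for
which at least $\tau$ integers $t\in[-2P,2P]$ satisfy
$$\|st\theta\|\le\tfrac16\quad\text{for all }s\in T.$$
Then
$$PQ\cdot\vol(\Theta)\>\ll\>P^\epsilon\,(P/\tau)^{j+1}\,(Q/|T|)^2,$$
uniformly in $T$ and $\tau$.
\end{lem}

\begin{proof}
Note that $|T|\le5Q$. For $\tau<2$ the claim follows from
$\vol(\Theta)\le1$. Let $\tau\ge2$, and consider
$$G(\theta)\>=\>\sum_{0<|t|\le2P}\Bigl|\sum_{s\in T}\e(st\theta)
\Bigr|^2.$$
On $\Theta$ we have $G\ge\tau|T|^2/8$. The integral of $G^2$ counts
the solutions of $t_1(s_1-s_2)=t_2(s_3-s_4)$ with $0<|t_i|\le2P$ and
$s_i\in T$. Both sides vanish for $O(P^2|T|^2)$ solutions. For the
others, $t_1,s_1,s_2,s_3$ leave $O(P^\epsilon)$ choices for
$(t_2,s_4)$, by the divisor bound. Therefore
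$$\int G^2\>\ll\>P^2|T|^2+P^{1+\epsilon}|T|^3\>\ll\>
P^{1+\epsilon}Q\,|T|^2.$$
This gives $PQ\cdot\vol(\Theta)\ll P^\epsilon(P/\tau)^2(Q/|T|)^2$,
which suffices since $P/\tau\ge\frac15$.
\end{proof}

\begin{prop}\label{bilinear}%
Fix $j\ge1$, and let $Q$ be an integer with $P\ll Q\ll P^j$. Let $u$
be a random form of degree $d$ and size $P$, and let $v$ be one of
degree $jd$ and size $Q$. Then $B(\alpha)=\E\,\e(\alpha(uv))$ is
nonnegative on $\T_{(j+1)d}$, and
$$\int B(\alpha)^{(j+1)^n+2^n}\,d\alpha\>\ll\>
P^\epsilon\,(PQ)^{-N_{(j+1)d}}.$$
\end{prop}

\begin{proof}
Put $h=jd$ and $\eta=(100N_dN_h)^{-1}$. The letters $a$, $b$,
$\gamma$ denote exponent vectors of degrees $d$, $h$, $d+h$
respectively, and exponent vectors are ordered lexicographically. For
$\alpha\in\T_{d+h}$ let
\begin{align*}
\mathcal U(\alpha)&\>=\>\bigl\{u\in\Z[\x]_d\colon|u|\le2P,\
\|\alpha(u\x^b)\|\le\eta/Q\text{ for all }b\bigr\},\\
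\mathcal V(\alpha)&\>=\>\bigl\{v\in\Z[\x]_h\colon|v|\le2Q,\
\|\alpha(\x^av)\|\le\eta/P\text{ for all }a\bigr\}.
\end{align*}
Let $T_a(\alpha)$ be the set of integers $t$ such that
$\mathcal U(\alpha)$ contains a form $t\x^a+(\text{smaller
monomials})$. Define $T'_b(\alpha)$ from $\mathcal V(\alpha)$ in the
same way. These sets contain $0$, and they have at most $5P$, resp.\
$5Q$, elements.
\smallskip

\emph{Step 1.} We claim that
\begin{equation}\label{profile}%
0\>\le\>B(\alpha)\>\ll\>P^\epsilon\,\min\Bigl\{\prod_a
\frac{|T_a(\alpha)|}P,\ \prod_b\frac{|T'_b(\alpha)|}Q\Bigr\}.
\end{equation}
By \ref{fejer} we have $B(\alpha)=\E\prod_bF_Q(\alpha(u\x^b))\ge0$.
Lemma \ref{pigeon}, applied to the forms with $|u|\le P$, gives a set
$\Omega$ with $\Omega-\Omega\subset\mathcal U(\alpha)$ and
$B(\alpha)\ll P^{\epsilon-N_d}|\Omega|$. If two elements of $\Omega$
have the same coefficients at all monomials larger than $\x^a$, then
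their coefficients at $\x^a$ differ by an element of $T_a(\alpha)$.
Choosing the coefficients in decreasing order, we find
$|\Omega|\le\prod_a|T_a(\alpha)|$. This proves the first upper bound.
The second follows by exchanging the roles of $u$ and~$v$.
\smallskip

\emph{Step 2.} Cut $\R/\Z$ into $D=\lceil PQ/\eta\rceil$ equal arcs.
Let $\gamma=a+b$, and let $\alpha,\alpha'\in\T_{d+h}$ be such that
$\alpha_\delta$ and $\alpha'_\delta$ lie in the same arc for every
$\delta<\gamma$. We claim that every $\omega$ in the arc containing
$\alpha_\gamma$ satisfies
\begin{equation}\label{forced}%
\|st(\omega-\alpha'_\gamma)\|\>\le\>\tfrac16\quad\text{for all }
t\in T_a(\alpha),\ s\in T'_b(\alpha').
\end{equation}
Choose $u=t\x^a+\cdots\in\mathcal U(\alpha)$ and
$v=s\x^b+\cdots\in\mathcal V(\alpha')$, where the dots stand for
smaller monomials. Expanding $v$, resp.\ $u$, into monomials shows
$$\|\alpha(uv)\|\le2N_h\eta,\qquad\|\alpha'(uv)\|\le2N_d\eta.$$
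On the other hand $uv=st\,\x^\gamma+\cdots$, and the absolute values
of the coefficients of $uv$ add up to at most $4N_dN_hPQ$. So the
monomials smaller than $\x^\gamma$ contribute at most $4N_dN_h\eta$
to $(\alpha-\alpha')(uv)$. Finally
$\|st(\omega-\alpha_\gamma)\|\le4\eta$. The left hand side of
\eqref{forced} is therefore at most $12N_dN_h\eta<\frac16$.
\smallskip

\emph{Step 3.} Fix powers of two $\tau_a$, $\tau'_b\ge1$ for all $a$
and $b$, and let $\mathcal A$ be the set of all $\alpha$ with
$$\tau_a\le|T_a(\alpha)|<2\tau_a,\qquad
\tau'_b\le|T'_b(\alpha)|<2\tau'_b\qquad\text{for all }a,\,b.$$
These Borel sets partition the torus, and $O(P^\epsilon)$ of them are
non-empty. Assume $\mathcal A\ne\emptyset$. We count the products of
arcs that meet $\mathcal A$, choosing the arcs in increasing order
of~$\gamma$.

Suppose that the arcs for all $\delta<\gamma$ have been chosen, and
fix one $\alpha'\in\mathcal A$ compatible with this choice. Let
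$a=a(\gamma)$ and $b=b(\gamma)$ be as in Lemma \ref{split}. Let
$\Theta$ be the set from Lemma \ref{onecoord} for $T=T'_b(\alpha')$
and $\tau=\tau_a$. By \eqref{forced}, every arc that can be chosen
for $\gamma$ is contained in $\alpha'_\gamma+\Theta$. So the number
of choices is at most
$$D\cdot\vol(\Theta)\>\ll\>P^\epsilon\,
\bigl(5P/\tau_{a(\gamma)}\bigr)^{j+1}
\bigl(5Q/\tau'_{b(\gamma)}\bigr)^2.$$
The numbers in parentheses are at least $1$. Multiplying over all
$\gamma$, and using the bounds from Lemma \ref{split}, we get
$$\vol(\mathcal A)\>\ll\>P^\epsilon\,D^{-N_{d+h}}\,
\Bigl(\prod_a\frac P{\tau_a}\Bigr)^{(j+1)^n}
\Bigl(\prod_b\frac Q{\tau'_b}\Bigr)^{2^n}.$$
Now use the first bound in \eqref{profile} for $(j+1)^n$ of the
factors $B(\alpha)$, and the second for the remaining $2^n$. The
integral over $\mathcal A$ is then $\ll P^\epsilon D^{-N_{d+h}}$.
Summing over the sets $\mathcal A$ proves the proposition.
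\end{proof}

\begin{cor}\label{multilinear}%
Fix $j\ge1$, and let $M_j=\prod_{i=2}^j(i^n+2^n)$. Let
$u_1,\dots,u_j$ be random forms of degree $d$, with sizes between $P$
and $4P$. Then $B_j(\alpha)=\E\,\e(\alpha(u_1\cdots u_j))$ is
nonnegative on $\T_{jd}$, and
$$\int B_j(\alpha)^{M_j}\,d\alpha\>\ll\>P^{\,\epsilon-jN_{jd}}.$$
\end{cor}

\begin{proof}
Nonnegativity follows from \ref{fejer}, by averaging over $u_j$
first. For $j=1$ we have $M_1=1$, and the integral is the probability
that $u_1=0$. Assume the claim for $j$, and let $w$ be a sum of $M_j$
independent copies of $u_1\cdots u_j$. Its characteristic function is
$B_j^{M_j}$. By Fourier inversion, $w$ takes each value with
probability $\ll P^{\epsilon-jN_{jd}}$.

Choose an integer $Q$ of order $P^j$ such that always $|w|\le Q/2$,
and let $v$ be a random form of degree $jd$ and size $Q$. By
\ref{fejer}, the distribution of $w$ is bounded by $O(P^\epsilon)$
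times that of $v$. Put $u=u_{j+1}$. For every fixed form $w_0$ the
number $\E_u\,\e(\alpha(uw_0))$ is nonnegative. So Jensen's
inequality gives
\begin{align*}
B_{j+1}(\alpha)^{M_j}&\>\le\>\E_u\,B_j\bigl(\alpha(u\,\cdot\,)
\bigr)^{M_j}\>=\>\E_w\E_u\,\e(\alpha(uw))\\
&\>\ll\>P^\epsilon\,\E_v\E_u\,\e(\alpha(uv)).
\end{align*}
Raise this to the power $(j+1)^n+2^n$ and apply Proposition
\ref{bilinear}, with the size of $u$ in place of~$P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Write $V=N_d$ and substitute $p=p^0+mu$. Then $u$ ranges over the
lattice points in a product of intervals of length at most $P$. The
phase is a polynomial in $u$ whose part of degree $k$ is
$cm^k\alpha(u^k)$. Let $\kappa=k!\,cm^k$. Weyl differencing, applied
$k-1$ times (\cite{bi}, Lemma 2.1), gives
$$\Bigl|\frac{S(\alpha)}{P^V}\Bigr|^{2^{k-1}}\ll\ P^{-(k-1)V}
\sum_{|u_1|,\dots,|u_{k-1}|\le P}\ \prod_a\min\Bigl\{1,\,
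\frac1{P\|\kappa\alpha(u_1\cdots u_{k-1}\x^a)\|}\Bigr\}.$$
For fixed $u_2,\dots,u_{k-1}$ apply Lemma \ref{pigeon} to the sum
over $u_1$, with $\eta=\frac16$, and subtract one element of $\Omega$
from all the others. This bounds the multiple sum by $O(P^\epsilon)$
times the number of tuples with $|u_i|\le2P$ and
$$\|\kappa\alpha(u_1\cdots u_{k-1}\x^a)\|\>\le\>\frac1{6P}
\quad\text{for all }a.$$
Define $B_k$ with random forms $u_1,\dots,u_{k-1}$ of size $4P$ and
$u_k$ of size $P$. By \ref{fejer}, each of the tuples just counted
contributes $\gg P^{-(k-1)V}$ to $B_k(\kappa\alpha)$, and all other
contributions are nonnegative. Hence
$$|P^{-V}S(\alpha)|^{2^{k-1}}\>\ll\>P^\epsilon B_k(\kappa\alpha).$$
Multiplication by $\kappa$ preserves Haar measure, and
$r_0=2^{k-1}M_k$. So the theorem follows from Corollary
\ref{multilinear}.
\end{proof}

\begin{rem}
Let $k=2$. Counting diagonal solutions shows that the estimate in
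Theorem \ref{mean} fails for even exponents below $4N_{2d}/N_d$. This
quotient tends to $2^{n+1}$ for $d\to\infty$. So our exponent
$2^{n+2}$ is within a factor of two of the best one that can hold for
all~$d$.
\end{rem}


\section{The Hasse principle}\label{seccircle}

Throughout this section let $V=N_d$, $N=N_{kd}$, $r_0=r(n,k)$ and
$r>r_0$. Given Theorem \ref{mean}, any power saving on the minor arcs
will do, even one that depends on~$d$.

\begin{lem}\label{weyl}%
There is $A=A(n,d,k)>0$ with the following property. If $S$ is as in
\ref{sums} and $|S(\alpha)|\ge\delta P^V$ with $0<\delta\le1$, then
there is an integer $1\le q\ll\delta^{-A}$ with
$\|q\alpha_\gamma\|\ll\delta^{-A}P^{-k}$ for all $\gamma$.
\end{lem}

\begin{proof}
We use Weyl's inequality in the following form (\cite{gt}, Lemma
4.4). Let $g(t)=\theta t^k+\cdots$ be a real polynomial, and assume
that the mean of $\e(g(t))$ over $L$ consecutive integers has
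absolute value at least $\delta$. Then
$\|q\theta\|\ll\delta^{-A_0}L^{-k}$ for some
$1\le q\ll\delta^{-A_0}$, where $A_0$ depends only on~$k$.

By polarization there are $v_1,\dots,v_N\in\Z[\x]_d$ whose $k$-th
powers form a basis of $\Q[\x]_{kd}$. For each $i$, the range of
summation of $S$ splits into $O(P^{V-1})$ arithmetic progressions
with difference $mv_i$, each of length at most $P+1$. On one of them
the sum has absolute value $\gg\delta P$, so its length is
$\gg\delta P$ as well. Along this progression the coefficient of
$t^k$ in the phase is $cm^k\alpha(v_i^k)$. We get
$1\le q_i\ll\delta^{-A_0}$ with
$\|q_icm^k\alpha(v_i^k)\|\ll\delta^{-A_0-k}P^{-k}$. Let $q$ be the
product of $|c|m^kq_1\cdots q_N$ with the index of the lattice
$\sum_i\Z v_i^k$ in $\Z[\x]_{kd}$.
\end{proof}

\begin{lab}\label{densities}%
Let $\phi$ be as in \ref{setup}. Fix boxes
$\mathcal K_1,\dots,\mathcal K_r$, an integer $m\ge1$ and a tuple
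$p^0\in(\Z[\x]_d)^r$, and put $\mathcal K=\prod_i\mathcal K_i$. For
$g\in\Z[\x]_{kd}$ let $R_P(g)$ be the number of integral tuples
$p\in P\mathcal K$ with $p\equiv p^0\pmod m$ and $\phi(p)=g$.

Let $\mu_\infty$ be the image under $\phi$ of Lebesgue measure on
$\mathcal K$. For a prime $\nu$ let $\mu_\nu$ be the image under
$\phi$ of the Haar measure of $(\Z_\nu[\x]_d)^r$, restricted to the
coset $p^0+m(\Z_\nu[\x]_d)^r$.
\end{lab}

\begin{prop}\label{asymptotic}%
Each $\mu_\nu$ has a continuous density $\sigma_\nu$, and
$$R_P(g)\>=\>P^{\,rV-kN}\Bigl(\sigma_\infty(g/P^k)\prod_{\nu<\infty}
\sigma_\nu(g)+o(1)\Bigr)$$
for $P\to\infty$, uniformly in $g$. Moreover there are numbers
$\epsilon_\nu\ge0$ with finite sum, depending only on $\phi$, such
that $|\sigma_\nu-1|\le\epsilon_\nu$ on $\Z_\nu[\x]_{kd}$ for all
primes $\nu\nmid m$.
\end{prop}

\begin{proof}
Let $S_i$ be the sum from \ref{sums} for the data
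$(\mathcal K_i,c_i,m,p_i^0)$. Then
\begin{equation}\label{orth}%
R_P(g)\>=\>\int_{\T_{kd}}S_1(\alpha)\cdots S_r(\alpha)\,
\e(-\alpha(g))\,d\alpha.
\end{equation}
Let $\Xi$ be the set of pairs $(\xi,\beta)$, where $\xi\in\T_{kd}$
has finite order and $\beta$ is a linear form on $\R[\x]_{kd}$. Give
$\Xi$ the product of counting measure and Lebesgue measure. If $\xi$
has order $q$, put
$\hgt(\xi,\beta)=\max\{q,\,\max_\gamma|\beta(\x^\gamma)|\}$ and
$$s_i(\xi)=(qm)^{-V}\!\!\sum_{\substack{p\bmod qm\\
p\equiv p_i^0\bmod m}}\!\!\e\bigl(c_i\xi(p^k)\bigr),\qquad
I_i(\beta)=\int_{\mathcal K_i}\e\bigl(c_i\beta(p^k)\bigr)\,dp.$$
Write $G_i(\xi,\beta)=s_i(\xi)I_i(\beta)$.

Let $H=P^{1/(2N+4)}$, and let $\Xi(H)$ be the set of pairs of height
at most $H$. Its measure is $O(H^{2N+1})$. For large $P$ the map
$(\xi,\beta)\mapsto\xi+P^{-k}\beta$ is injective on $\Xi(H)$, since
different $\xi$ of order at most $H$ have distance at least $H^{-2}$.
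Denote its image by $\mathfrak M$. Splitting $S_i$ into residue
classes modulo $qm$, and comparing the resulting Riemann sums with
$I_i$, we get
\begin{equation}\label{major}%
P^{-V}S_i(\xi+P^{-k}\beta)\>=\>G_i(\xi,\beta)+O(H^2/P)
\quad\text{on }\Xi(H).
\end{equation}
Both sides are bounded, and the integral of the error term over
$\Xi(H)$ is $O(H^{-1})$.

Outside $\mathfrak M$ we have $|S_i|\ll P^VH^{-1/A}$ by Lemma
\ref{weyl}. Since $r>r_0$, Theorem \ref{mean} and H\"older's
inequality show that the complement of $\mathfrak M$ contributes
$$\ll\>P^{\,rV-kN+\epsilon}H^{-1/A}\>=\>o(P^{\,rV-kN})$$
to \eqref{orth}.

Next we show that $G_1\cdots G_r$ is integrable on $\Xi$. Theorem
\ref{mean} and \eqref{major} give
$\int_{\Xi(H)}|G_i|^{r_0}\ll H^\epsilon$. Moreover
\begin{equation}\label{decay}%
|G_i(\xi,\beta)|\>\ll\>\hgt(\xi,\beta)^{-1/A}.
\end{equation}
Indeed, let $|G_i(\xi,\beta)|>\delta>0$. For large $P$, \eqref{major}
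and Lemma \ref{weyl} give $1\le q\ll\delta^{-A}$ such that all
coordinates of $q\xi+qP^{-k}\beta$ are within $O(\delta^{-A}P^{-k})$
of an integer. If $P$ is large enough this forces $q\xi=0$, and then
$\hgt(\xi,\beta)\ll\delta^{-A}$. This proves \eqref{decay}. It
follows that the integral of $|G_i|^r$ over the pairs with
$H/2<\hgt\le H$ is $\ll H^{\epsilon-1/A}$. Summing over
$H=2,4,8,\dots$ and using H\"older's inequality, we obtain
integrability.

Put $s=s_1\cdots s_r$ and $I=I_1\cdots I_r$. Since $s(0)>0$, $I(0)>0$
and $I$ is continuous, both $\sum_\xi|s(\xi)|$ and $\int|I|$ are
finite. By \eqref{major} we conclude that
$$P^{\,kN-rV}R_P(g)\>=\>\sum_\xi s(\xi)\,\e(-\xi(g))\cdot
\int I(\beta)\,\e\bigl(-\beta(g/P^k)\bigr)\,d\beta\ +\ o(1),$$
uniformly in $g$. The function $I$ is the Fourier transform of
$\mu_\infty$. So $\mu_\infty$ has a continuous density, and the
integral equals $\sigma_\infty(g/P^k)$.

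The characters of $\Z_\nu[\x]_{kd}$ are the $\xi$ of $\nu$-power
order. By the Chinese remainder theorem,
$s(\xi)=\prod_\nu\hat\mu_\nu(\xi_\nu)$, where $\xi_\nu$ is the
$\nu$-primary part of $\xi$. So each $\hat\mu_\nu$ is summable,
$\mu_\nu$ has a continuous density, and the series equals
$\prod_\nu\sigma_\nu(g)$. For $\nu\nmid m$, the measure $\mu_\nu$ is
a probability measure, and it is the same as in the case $m=1$.
Define $\epsilon_\nu=\sum_{\xi\ne0}|\hat\mu_\nu(\xi)|$ using $m=1$.
Then $|\sigma_\nu-1|\le\epsilon_\nu$, and $\sum_\nu\epsilon_\nu$ is
finite because $s$ is summable for $m=1$.
\end{proof}

\begin{lab}\label{hasseproof}%
We now prove Theorem \ref{hasse}. Choose a finite set $\Pi$ of primes
that contains those at which we want to approximate, and such that
$\sum_{\nu\notin\Pi}\epsilon_\nu\le\frac12$. The latter condition
does not involve $f$. So we may multiply all the $p^{(\nu)}$ by a
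positive integer, and $f$ by its $k$-th power, and assume that $f$ is
integral and that $p^{(\nu)}$ is defined over $\Z_\nu$ for
$\nu\in\Pi$.

Let $m$ be a product of high powers of the primes in $\Pi$. Choose
$p^0$ congruent to $p^{(\nu)}$ modulo $m\Z_\nu$ for all $\nu\in\Pi$,
and let $\mathcal K$ be a product of small boxes centred at
$p^{(\infty)}$. For $\nu\in\Pi\cup\{\infty\}$ the map $\phi$ is a
submersion at $p^{(\nu)}$. Hence, near $f$, the measure $\mu_\nu$
dominates a positive multiple of Haar measure, and so
$\sigma_\nu(f)>0$. Moreover
$\prod_{\nu\notin\Pi\cup\{\infty\}}\sigma_\nu(g)\ge\frac12$ for every
integral form~$g$.

Let $P\to\infty$ through integers that converge to $1$ in $\Z_\nu$
for each $\nu\in\Pi$. Then $\sigma_\nu(P^kf)\to\sigma_\nu(f)$ for
these $\nu$. By Proposition \ref{asymptotic} we eventually have
$R_P(P^kf)>0$. If $p$ is one of the tuples counted, then $p/P$ is a
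rational solution of $\phi=f$. It lies in $\mathcal K$, and for large
$P$ it is congruent to $p^{(\nu)}$ modulo $m\Z_\nu$ for all
$\nu\in\Pi$. This proves the theorem.
\qed
\end{lab}

Although the ring $\Z[x]$ has infinite Pythagoras number \cite{cdlr},
the uniformity in Proposition \ref{asymptotic} also gives a result
over the integers.

\begin{cor}
Let $r>r(n,k)$, and assume that $0\ne f\in\R[\x]_{kd}$ has a regular
representation as a sum of $r$ $k$-th powers. Then there are an open
cone $C$ containing $f$ and an integer $M\ge1$ such that every
$g\in C\cap M\Z[\x]_{kd}$ with $|g|$ sufficiently large is a sum of
$r$ $k$-th powers of forms in $\Z[\x]_d$.
\end{cor}

\begin{proof}
Take $m=1$, and choose $\mathcal K$ and $\Pi$ as in \ref{hasseproof}.
The proof of Theorem \ref{powers} shows that $0$ has a regular
representation over $\Z_\nu$, so $\sigma_\nu(0)>0$ for every prime
$\nu$. Hence, for suitable $M$, the product
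$\prod_{\nu<\infty}\sigma_\nu$ has a positive lower bound on
$M\Z[\x]_{kd}$. Likewise $\sigma_\infty$ has a positive lower bound
on a neighbourhood of $f$. If $C$ is narrow enough and $g\in C$ is
large, then $g/P^k$ lies in this neighbourhood for some large integer
$P$. So $R_P(g)>0$.
\end{proof}


\section{The rational Pythagoras number}\label{secpyth}

Corollary \ref{interior} says nothing about the boundary of
$\Sigma_{n,2d}$. The real rank reduction argument does not help there
either, since it moves along a line to the boundary of the cone of
positive semidefinite matrices, and the end point is usually
irrational. Nevertheless its conclusion holds over $\Q$, up to a
constant factor.

\begin{thm}\label{ratpataki}%
Let $W$ and $E$ be finite-dimensional $\Q$-vector spaces with
$\dim(E)\le N$, where $N\ge1$, and let $\Phi\colon\sfS^2W\to E$ be
linear. For every positive semidefinite $G\in\sfS^2W$ there is a
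positive semidefinite $G'\in\sfS^2W$ with $\Phi(G')=\Phi(G)$ and of
rank at most $4\lceil\sqrt{3N}\,\rceil-2$.
\end{thm}

\begin{cor}\label{pythq}%
For all $n,\,d\ge1$ we have
$$p(n,2d)\>\le\>p_\Q(n,2d)\>\le\>7\sqrt{N_{2d}}+5.$$
In particular, $p_\Q(n,2d)=O(d^{(n-1)/2})$ for fixed $n$.
\end{cor}

\begin{proof}
Apply the theorem to the product map $\sfS^2\Q[\x]_d\to\Q[\x]_{2d}$,
and use \ref{rational} to pass from rank $\rho$ to $\rho+3$ squares.
\end{proof}

In the proof of Theorem \ref{ratpataki} we write $uv\in E$ for the
image under $\Phi$ of $\frac12(u\otimes v+v\otimes u)$. For subspaces
$U,U'\subset W$ let $UU'$ be the span of all $uu'$ with $u\in U$,
$u'\in U'$. Put $m=\lceil\sqrt{3N}\,\rceil$.

\begin{lem}\label{subspaces}%
There are subspaces $W_1,\,U\subset W$ with $\dim(W_1)\le m$,
$\dim(W/U)<m$ and $UU\subset W_1W_1$.
\end{lem}

\begin{proof}
By the rank of a linear form $\psi$ on $E\otimes\C$ we mean the rank
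of the bilinear form $\psi(uv)$. Assume that $\psi$ has rank
$\rho\ge m$. In a nondegenerate quadratic space of dimension $\rho$,
the $m$-tuples that span a totally isotropic subspace of dimension
$j$ form a set which is empty or has codimension
$$(\rho-j)(m-j)+\binom{j+1}2\>\ge\>(m-j)^2+\frac{j^2}2\>\ge\>
\frac{m^2}3\>\ge\>N.$$
So the tuples $(w_1,\dots,w_m)\in(W\otimes\C)^m$ with
$\psi(w_iw_l)=0$ for all $i,l$ have codimension at least $N$. Up to
scaling, $\psi$ varies in a family of dimension less than $N$. Hence
there is a rational tuple that satisfies these equations for no
$\psi$ of rank at least $m$. Let $W_1$ be its span.

Let $\Psi$ be the space of rational linear forms on $E$ that vanish
on $W_1W_1$. Choose $\psi_0\in\Psi$ of maximal rank, and let $U$ be
the kernel of its bilinear form. Then $\dim(W/U)<m$. As in Flanders'
theorem \cite{fl}, every $\psi\in\Psi$ vanishes on $UU$. Indeed,
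suppose $\psi(u^2)\ne0$ with $u\in U$, and let $W_0$ be a complement
of $U$. The determinant of $\psi_0+t\psi$ on $W_0\oplus\Q u$ is
$$t\,\psi(u^2)\det(\psi_0|_{W_0})+O(t^2).$$
It is nonzero for some rational $t$, contradicting maximality. Hence
$UU\subset W_1W_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratpataki}]
Replace $W$ by the range of $G$, and then $E$ by $WW$. Now $G$ is
positive definite and $\Phi$ is surjective. So $f=\Phi(G)$ lies in
the interior of the cone $\Sigma\subset E\otimes\R$ of sums of
squares of elements of $W\otimes\R$.

Let $W_1$ and $U$ be as in Lemma \ref{subspaces}. Let $e_1,\dots,e_s$
be a basis of a complement of $U$, so that $s\le m-1$, and put
$W_2=W_1+\sum_i\Q e_i$. Then $UU\subset W_2W_2$, and
$E=W_2W_2+\sum_ie_iU$. Choose linear maps $u_i\colon E\to U$ with
$$y-2\sum_ie_iu_i(y)\>\in\>W_2W_2\quad\text{for all }y\in E.$$
Choose also a linear section $\lambda\colon W_2W_2\to\sfS^2W_2$ of
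$\Phi$, and a positive definite $G_0\in\sfS^2W_2$. For $y\in E$ put
$$G(y)\>=\>\sum_{i=1}^s\bigl(e_i+u_i(y)\bigr)^{\otimes2}+G_0+
\lambda\Bigl(y-2\sum_ie_iu_i(y)-\sum_iu_i(y)^2\Bigr).$$
This tensor is rational, has rank at most $s+\dim(W_2)\le3m-2$, and
is positive semidefinite for small $y$. It satisfies
$\Phi(G(y))=g_0+y$, where $g_0=\Phi(G_0)+\sum_ie_i^2$.

Choose a rational $\delta>0$ with $f-\delta g_0\in\Sigma$. By the
real rank bound \cite{ba}, \cite{pa}, this element is a sum of $\rho$
real squares with $\binom{\rho+1}2\le N$, hence a sum of $m$ real
squares. Approximate their entries by $w_1,\dots,w_m\in W$. Then
$f-\sum_iw_i^2=\delta(g_0+y)$, where $y\in E$ is as small as we wish.
So $G'=\sum_iw_i^{\otimes2}+\delta\,G(y)$ has the required
properties.
\end{proof}

\begin{rem}
By the lower bounds of \cite{sch}, the order of growth in Corollary
\ref{pythq} is the true one for $n=3$, and also for $n\ge4$ if the
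Iarrobino--Kanev conjecture holds. In view of Corollary
\ref{interior}, it is natural to ask whether $p_\Q(n,2d)-p(n,2d)$
stays bounded for fixed $n$ and $d\to\infty$. Only forms on the
boundary of $\Sigma_{n,2d}$ could prevent this.
\end{rem}


\end{document}
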